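\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\dz}{\dot{z}}
\newcommand{\dg}{\dot{\gamma}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}

\title{On the Zoll property for non-smooth convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Ekeland--Hofer capacities of every convex body in $\R^{2n}$ satisfy $c_{n+1}>c_1$, with an explicit gap. Thus the systolic $S^1$-index is at most $n$, which is sharp. We then show, with no regularity assumption, that $c_n=c_1$ if and only if the closed characteristics of minimal action cover the boundary with non-zero degree. In this case all the Ekeland--Hofer capacities are those of a ball.
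\end{abstract}

\section{Introduction and main results}

Ekeland and Hofer \cite{EH87,EH90} attached to a convex body $K\subset\R^{2n}$ a sequence of symplectic capacities $c_1(K)\le c_2(K)\le\dots$, which is now known to agree with the sequence of Gutt and Hutchings \cite{GH} (see Section \ref{capacities_section}). The first term is the Ekeland--Hofer--Zehnder capacity, that is, the least action of a closed characteristic on $\partial K$. The closed characteristics with this action are called systoles. For a ball one has $c_k=\lceil k/n\rceil c_1$.

When $K$ is smooth and strongly convex, coincidences at the beginning of the sequence are well understood. The systoles are disjoint circles in a sphere of dimension $2n-1$, and Lusternik--Schnirelmann theory gives $c_{n+1}(K)>c_1(K)$. By a theorem of Ginzburg, G\"urel and Mazzucchelli \cite{GGM}, one has $c_n(K)=c_1(K)$ exactly when $K$ is Zoll, meaning that every characteristic is a systole.

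Many of the bodies of interest are not smooth. For instance, the counterexample of Haim-Kislev and Ostrover to Viterbo's conjecture \cite{HKO} is a polytope. On such a body characteristics may merge and branch, the systoles may form an infinite dimensional space, and the arguments above break down. Approximation by smooth bodies does not preserve either a strict inequality or the equality $c_n=c_1$.

Matijevi\'c \cite{M2} began the study of these questions for general convex bodies. He defined the \emph{systolic $S^1$-index} of $K$ as the Fadell--Rabinowitz index of its space of systoles, and proved that it equals the largest $k$ with $c_k(K)=c_1(K)$. He called $K$ \emph{generalized Zoll} when this index is at least $n$. He recovered the smooth picture under the assumption that at most one systole passes through each point. Without this assumption his upper bound for the index is $4n^3$. Haim-Kislev \cite{HK2} has since related the generalized Zoll property to additivity of $c_1$ under hyperplane cuts. To the best of our knowledge, two basic questions have remained open. Is the index always at most $n$? Does a systole pass through every boundary point of a generalized Zoll body? We answer both affirmatively.

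\begin{theorem}
\label{gap_theorem}
For every convex body $K\subset\R^{2n}$,
\[
c_{n+1}(K)\ \ge\ \Big(1+\frac{1}{200\,(2n+1)^8}\Big)\,c_1(K).
\]
If $K$ is centrally symmetric, then $c_{n+1}(K)\ge\big(1+\frac1{51200}\big)c_1(K)$ in every dimension.
\end{theorem}

We are not aware of an earlier gap that is uniform in $K$, even among smooth bodies.

\begin{corollary}
\label{index_corollary}
The systolic $S^1$-index of every convex body in $\R^{2n}$ is at most $n$.
\end{corollary}

\begin{remark}
The ball shows that Corollary \ref{index_corollary} is sharp. We do not claim this for the constants in Theorem \ref{gap_theorem}, and we do not know whether $c_{n+1}\ge2c_1$ always holds (cf.\ Remark \ref{coefficients_remark}).
\end{remark}

The proof rests on an idea from Haim-Kislev's work on the capacity of polytopes \cite{HK}. Reordering the velocities of a loop leaves Clarke's dual functional unchanged, and changes the symplectic area by an explicit amount. In \cite{HK} this is used to produce one systole of a simple form. Here we use it to constrain all the systoles at once. We identify $\R^{2n}$ with $\C^n$, and write $\Gamma(K)$ for the space of systoles $\gamma:\R/\Z\to\partial K$, parametrized proportionally to action, with the topology of uniform convergence.

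\begin{theorem}
\label{triangle_theorem}
Let $K\subset\R^{2n}$ be a convex body and let $\gamma\in\Gamma(K)$. Then
\[
\omega\big(\gamma(s)-\gamma(r),\gamma(t)-\gamma(s)\big)\ge0\qquad\text{whenever } r\le s\le t\le r+1,
\]
and the first Fourier coefficient $\int_0^1e^{-2\pi it}\gamma(t)\,dt\in\C^n$ is not zero.
\end{theorem}

The first Fourier coefficient is therefore an equivariant map from $\Gamma(K)$ to $\C^n\setminus\{0\}$. It takes over the role played in the smooth case by the embedding of $\Gamma(K)$ in $\partial K$. Combining it with the cutting and gluing of loops, we extend the theorem of \cite{GGM} on Zoll bodies to all convex bodies.

\begin{theorem}
\label{zoll_theorem}
For a convex body $K\subset\R^{2n}$ the following are equivalent.
\begin{enumerate}
\item[(1)] $c_n(K)=c_1(K)$.
\item[(2)] The evaluation map $\ev:\Gamma(K)\to\partial K$, $\ev(\gamma)=\gamma(0)$, induces a non-zero map on rational \v Cech cohomology in degree $2n-1$.
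\item[(3)] $c_k(K)=\lceil k/n\rceil\,c_1(K)$ for every $k\ge1$.
\end{enumerate}
When these hold, every point of $\partial K$ lies on a systole.
\end{theorem}

\begin{remark}
Condition (2) cannot be weakened to the surjectivity of $\ev$. Every boundary point of the product of two discs of area one lies on a systole, but this body has $c_k=k$ (see \cite{GH}).
\end{remark}

Section \ref{preliminary_section} collects the definitions and the known facts that we need. Theorem \ref{gap_theorem}, Corollary \ref{index_corollary} and Theorem \ref{triangle_theorem} are proved in Section \ref{triangle_section}, and Theorem \ref{zoll_theorem} is proved in Section \ref{zoll_section}.

\section{Preliminaries}
\label{preliminary_section}

\subsection{Systoles of convex bodies}

Let $J$ be multiplication by $i$, let $\omega(x,y)=\langle Jx,y\rangle$, and let $S^1=\R/\Z$. The action of a closed loop $z:[0,T]\to\R^{2n}$ is
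\begin{equation}
\label{action_equation}
A(z)=\frac12\int_0^T\omega(z,\dz)\,dt=\frac12\iint_{0<s<t<T}\omega\big(\dz(s),\dz(t)\big)\,ds\,dt .
\end{equation}

A convex body is a compact convex set with non-empty interior. Our statements are invariant under translations, so we place the centroid of $K$ at the origin. Then $-K\subset 2nK$, and $K=-K$ in the centrally symmetric case. We write $h_K$ for the support function and $g_K$ for the gauge function of $K$. Throughout the paper $c=c_1(K)$.

\begin{definition}
The space $\Gamma=\Gamma(K)$ consists of the Lipschitz loops $\gamma:S^1\to\partial K$ with $\dg\in cJ\partial g_K^2(\gamma)$ almost everywhere. Equivalently, $\gamma$ takes values in $K$ and
\begin{equation}
\label{systole_equation}
\langle\gamma,-J\dg\rangle=h_K(-J\dg)=2c\qquad\text{almost everywhere}.
\end{equation}
\end{definition}

These loops have action $c$ and a common Lipschitz constant. A uniform limit of them lies in $K$, has action $c$, and satisfies $h_K(-J\dg)\le2c$. These three properties force \eqref{systole_equation}, so $\Gamma$ is compact.

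\subsection{Clarke's dual action principle}

For $z\in W^{1,2}(S^1,\R^{2n})$ put
\[
I_K(z)=\frac14\int_0^1h_K^2(-J\dz)\,dt,
\]
and consider, with the $W^{1,2}$ topology, the sets
\[
\E=\Big\{z:\int_0^1z\,dt=0,\ A(z)=1\Big\},\qquad \E_T=\{z\in\E:I_K(z)<T\}.
\]
Let $\Sigma$ be the set of minimizers of $I_K$ on $\E$, with the topology of uniform convergence. We use the dual action principle of Clarke \cite{Clarke} in the following form, which requires no smoothness (see \cite{AO}).

\begin{lemma}
\label{clarke_lemma}
The minimum of $I_K$ on $\E$ is $c$, and $\gamma\mapsto c^{-1/2}\big(\gamma-\int_0^1\gamma\,dt\big)$ maps $\Gamma$ onto $\Sigma$.
\end{lemma}

In particular $\Sigma$ is compact, and by homogeneity
\begin{equation}
\label{isoperimetric_equation}
I_K(z)\ge c\,A(z)\qquad\text{for every }z\in W^{1,2}(S^1,\R^{2n}).
\end{equation}
Two loops in one fiber of the map $\Gamma\to\Sigma$ have the same velocity, so \eqref{systole_equation} shows that the fibers are convex. By the Vietoris--Begle theorem \cite{Spanier}, this map induces an isomorphism in \v Cech cohomology.

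The next lemma lets us pass between $\Sigma$ and the sets $\E_T$ (cf.\ \cite{M2}).

\begin{lemma}
\label{approximation_lemma}
\begin{enumerate}
\item[(a)] Every neighbourhood of $\Sigma$ in $C^0(S^1,\R^{2n})$ contains $\E_T$ for some $T>c$.
\item[(b)] For all $T>c$ and $\eta>0$ there is a continuous map $m:\Sigma\to\E_T$ with $\|m(z)-z\|_\infty<\eta$ for all $z\in\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
A minimizing sequence in $\E$ is bounded in $W^{1,2}$, so a subsequence converges weakly and uniformly. The action passes to the limit and $I_K$ is weakly lower semicontinuous. Hence the limit lies in $\Sigma$, which proves (a).

For (b), convolve with a smooth probability density on $S^1$. This operation is continuous from $C^0$ to $W^{1,2}$, and by Jensen's inequality it does not increase $I_K$. The loops in $\Sigma$ have a common Lipschitz constant. Therefore, as the support of the density shrinks to $0$, the smoothed loop tends to $z$ and its action tends to $1$, uniformly in $z\in\Sigma$. It remains to divide the smoothed loop by the square root of its action.
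\end{proof}

\subsection{The higher capacities}
\label{capacities_section}

Homology and cohomology have rational coefficients unless we say otherwise. For an $S^1$-space $Z$, let $u\in H^2_{S^1}(Z)$ be the Euler class. The Fadell--Rabinowitz index \cite{FR} is
\[
\ind(Z)=\inf\{m\ge0:u^m=0\}.
\]
An equivariant map $Z\to Z'$ gives $\ind(Z)\le\ind(Z')$, and $\ind(\C^n\setminus\{0\})=n$. We shall also use the Gysin sequence
\begin{equation}
\label{gysin_equation}
H^{2m-1}(Z)\xrightarrow{\ \pi_*\ }H^{2m-2}_{S^1}(Z)\xrightarrow{\ \cup\,u\ }H^{2m}_{S^1}(Z),
\end{equation}
which is exact and natural in $Z$.

The circle acts on $\E_T$ by shifting time. Following \cite{EH87}, set
\[
c_k(K)=\inf\{T:\ind(\E_T)\ge k\}.
\]
For smooth strongly convex bodies these numbers are the Gutt--Hutchings capacities, by Matijevi\'c \cite{M1}, and hence the Ekeland--Hofer capacities, by Gutt and Ramos \cite{GR}. All three sequences are monotone under inclusion and $2$-homogeneous, so they agree on all convex bodies. Since $K$ contains a ball, $c_k(K)\to\infty$. Thus $\ind(\E_T)$ is finite for every $T$.

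\section{Triangles inscribed in action minimizing orbits}
\label{triangle_section}

The idea of the proof of Theorem \ref{triangle_theorem} is as follows. Three points on a loop cut it into three arcs. Exchanging two of the arcs reverses the triangle spanned by the three points, and keeps the area between each arc and its chord. On a minimizer, therefore, no inscribed triangle has negative area. We then integrate the areas of these triangles against the areas of the corresponding triangles in a round circle. By an identity of Cauchy--Binet type, only the first harmonic of the loop survives. The same kind of positivity is classical for convex curves in the plane, as in the Rad\'o--Kneser--Choquet theorem. To obtain Theorem \ref{gap_theorem} we carry out the argument for almost minimizers.

The first lemma is the rearrangement of \cite[Section 3]{HK}, applied to two arbitrary consecutive arcs.

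\begin{lemma}
\label{swap_lemma}
Let $z\in\E$ satisfy $I_K(z)\le(1+\delta)c$. Then for all $r\le s\le t\le r+1$,
\[
\omega\big(z(s)-z(r),z(t)-z(s)\big)\ge-\delta .
\]
\end{lemma}

\begin{proof}
Let $z'$ be a loop whose velocity runs through $\dz|_{[s,t]}$, then $\dz|_{[r,s]}$, and then $\dz|_{[t,r+1]}$. It is closed, and $I_K(z')=I_K(z)$. In the double integral \eqref{action_equation}, taken over $[r,r+1]$, the only pairs of times whose order changes are those in $[r,s]\times[s,t]$. Hence
\[
A(z')=1-\omega\big(z(s)-z(r),z(t)-z(s)\big).
\]
By \eqref{isoperimetric_equation}, $A(z')\le1+\delta$.
\end{proof}

For a loop $z$ write
\[
p(z)=\int_0^1\cos(2\pi t)\,z(t)\,dt,\qquad q(z)=\int_0^1\sin(2\pi t)\,z(t)\,dt .
\]
Its first Fourier coefficient is $F(z)=p(z)-Jq(z)$, and
\begin{equation}
\label{fourier_equation}
\omega(F,q)=\omega(p,q)+|q|^2 .
\end{equation}
Thus $F\ne0$ whenever $\omega(p,q)>0$.

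Put $G(a)=\int_0^1\omega\big(z(t),z(t+a)\big)dt$. This function is odd and $1$-periodic, so $G(1-a)=-G(a)$. On the triangle $\Delta=\{(a,b):a,b\ge0,\ a+b\le1\}$ define
\begin{align*}
D(a,b)&=\int_0^1\omega\big(z(t+a)-z(t),\,z(t+a+b)-z(t+a)\big)\,dt\\
&=G(a)+G(b)+G(1-a-b),\\
W(a,b)&=\sin2\pi a+\sin2\pi b+\sin2\pi(1-a-b)\\
&=4\sin(\pi a)\sin(\pi b)\sin\big(\pi(1-a-b)\big)\ \ge\ 0 .
\end{align*}

\begin{lemma}
\label{identity_lemma}
For every $z\in\E$ one has $\int_\Delta DW=3\,\omega(p,q)$. Moreover, $\int_\Delta W=\frac3{2\pi}<\frac12$.
\end{lemma}

\begin{proof}
Integration in $b$ gives
\[
\int_0^{1-a}W(a,b)\,db=\frac12\sin2\pi a+\Big[\Big(\frac12-a\Big)\sin2\pi a+\frac{1-\cos2\pi a}{\pi}\Big],
\]
and the integral of this over $[0,1]$ is $\frac3{2\pi}$. The bracket is invariant under $a\mapsto1-a$, so its product with $G$ has integral zero. By the symmetry between $a$, $b$ and $1-a-b$,
\[
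\int_\Delta DW=3\int_\Delta G(a)W(a,b)=\frac32\int_0^1G(a)\sin2\pi a\,da .
\]
On the other hand, $\omega$ is antisymmetric, so
\[
\omega(p,q)=\frac12\int_0^1\!\!\int_0^1\sin\big(2\pi(t-s)\big)\,\omega\big(z(s),z(t)\big)\,ds\,dt=\frac12\int_0^1G(a)\sin2\pi a\,da .\qedhere
\]
\end{proof}

The next estimate involves the maximum of $\omega$ on the polar body $K^\circ=\{h_K\le1\}$, a quantity studied by Gluskin and Ostrover \cite{GO}.

\begin{proposition}
\label{positivity_proposition}
Let $\rho\ge1$ satisfy $c\,|\omega(v,w)|\le\rho$ for all $v,w\in K^\circ$, and put $\delta=1/(200\rho^4)$. If $z\in\E$ and $I_K(z)\le(1+\delta)c$, then $\omega(p(z),q(z))>0$.
\end{proposition}

\begin{proof}
The function $G$ is of class $C^2$, with
\[
G(0)=0,\qquad G'(0)=2A(z)=2,\qquad G''(a)=-\int_0^1\omega\big(\dz(t),\dz(t+a)\big)\,dt .
\]
Since $\omega$ is $J$-invariant, the assumption gives $|\omega(x,y)|\le\frac\rho c\,h_K(-Jx)\,h_K(-Jy)$ for all $x,y$. By the Cauchy--Schwarz inequality,
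\[
|G''|\le\frac{4\rho}{c}I_K(z)\le M,\qquad\text{where } M:=8\rho\ge8 .
\]

Fix $a$ with $0\le a\le2/M\le\frac14$. For $x\in[0,a]$ we have $G(x)\ge2x-Mx^2/2\ge x$. Since $\int_a^{1-a}G=0$,
\begin{equation}
\label{slice_equation}
\int_0^{1-a}D(a,b)\,db=(1-a)G(a)+2\int_0^aG(x)\,dx\ge\frac{3a}4 .
\end{equation}
Next, $D(a,b)=G(a)+G(b)-G(a+b)$ gives $|D(a,b)|\le Mab$. By symmetry also $|D(a,b)|\le Ma(1-a-b)$. Put $\beta=1/(2\sqrt M)$. The two intervals of length $\beta$ at the ends of $[0,1-a]$ are disjoint, and together they contribute at most $Ma\beta^2=a/4$ to \eqref{slice_equation}. Hence
\[
\int_\beta^{1-a-\beta}D(a,b)\,db\ge\frac a2 .
\]
On this range of $b$, both $b$ and $1-a-b$ lie in $[\beta,1-\beta]$, so
\[
W(a,b)\ge4\cdot2a\cdot(2\beta)^2=\frac{8a}M .
\]

By Lemma \ref{swap_lemma}, $D+\delta\ge0$ on all of $\Delta$. We may therefore discard the rest of $\Delta$, and obtain
\[
\int_\Delta(D+\delta)W\ge\int_0^{2/M}\frac{8a}M\cdot\frac a2\,da=\frac{32}{3M^4}=\frac1{384\rho^4}.
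\]
Lemma \ref{identity_lemma} now gives $3\,\omega(p,q)\ge\frac1{384\rho^4}-\frac1{400\rho^4}>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{triangle_theorem}]
By Lemma \ref{clarke_lemma}, a translation and a dilation take $\gamma$ to a loop $z\in\Sigma$. The first claim is Lemma \ref{swap_lemma} with $\delta=0$. The second follows from \eqref{fourier_equation} and Proposition \ref{positivity_proposition}, which applies for some $\rho$ because $K^\circ$ is compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap_theorem} and Corollary \ref{index_corollary}]
Let $v,w\in K^\circ$. The parallelogram with sides $\pm Jv$ and $\pm Jw$, suitably oriented, has action $|\omega(v,w)|$. Parametrize it so that $h_K(-J\dz)$ is constant. Then \eqref{isoperimetric_equation} reads
\[
c\,|\omega(v,w)|\le\frac14\big(h_K(v)+h_K(-v)+h_K(w)+h_K(-w)\big)^2 .
\]
Since $-K\subset2nK$, we may take $\rho=(2n+1)^2$ in Proposition \ref{positivity_proposition}. If $K=-K$ we may take $\rho=4$.

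Let $T=\big(1+\frac1{200\rho^4}\big)c$. By Proposition \ref{positivity_proposition} and \eqref{fourier_equation}, $F$ maps $\E_T$ to $\C^n\setminus\{0\}$. It is continuous, and $F(z(\cdot+\theta))=e^{2\pi i\theta}F(z)$. Hence $\ind(\E_T)\le n$, and so $c_{n+1}(K)\ge T$. The map $F$ is also continuous for uniform convergence, so the space of systoles has index at most $n$.
\end{proof}

\section{Cutting and gluing on generalized Zoll bodies}
\label{zoll_section}

We prove Theorem \ref{zoll_theorem} through a fourth condition, which concerns the chord map
\[
\chi(z)=z(0)-z(\tfrac12).
\]
This map does not vanish on $\E_{2c}$. Indeed, if $\chi(z)=0$, then the two halves of $z$ are closed loops. Stretch them to loops $z'$ and $z''$ of period one. By \eqref{isoperimetric_equation},
\[
I_K(z)=2I_K(z')+2I_K(z'')\ge2c\big(A(z')+A(z'')\big)=2c .
\]
The fourth condition is the following.
\begin{enumerate}
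\item[$(*)$] For every $T\in(c,2c)$, the map $\chi:\E_T\to\R^{2n}\setminus\{0\}$ is non-zero on homology, or equivalently on cohomology, in degree $2n-1$.
\end{enumerate}
It is enough to check $(*)$ for $T$ close to $c$.

\begin{proposition}
\label{degree_proposition}
In Theorem \ref{zoll_theorem}, condition (1) implies $(*)$, and condition (2) is equivalent to $(*)$.
\end{proposition}

\begin{proof}
Let $o$ generate $H^{2n-1}(\R^{2n}\setminus\{0\})$. We first show that $F$ and $\chi$ are homotopic on $\E_T$ for $T$ close to $c$. Let $z\in\Sigma$ and $0\le t\le\frac12$, and let $P_0,P_1,P_2,P_3$ be the values of $z$ at the times $0,t,\frac12,1-t$. By Lemma \ref{swap_lemma},
\[
\omega(P_0-P_2,P_1-P_3)=\omega(P_1-P_0,P_2-P_1)+\omega(P_3-P_2,P_0-P_3)\ge0 .
\]
Since $q=\int_0^{1/2}\sin(2\pi t)\big(z(t)-z(1-t)\big)dt$, it follows that $\omega(\chi,q)\ge0$. Proposition \ref{positivity_proposition} and \eqref{fourier_equation} give $\omega(F,q)>0$. As $\chi(z)\ne0$, the segment from $F(z)$ to $\chi(z)$ misses the origin. This is an open condition in $C^0$, so by Lemma \ref{approximation_lemma}(a) it holds on $\E_T$ for $T$ close to $c$. For such $T$ we get $F^*o=\chi^*o$ on $\E_T$.

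Assume (1), so that $u^{n-1}\ne0$ on $\E_T$ for all $T>c$. By \eqref{gysin_equation}, the class $\pi_*o$ is a non-zero multiple of $u^{n-1}$ on $\C^n\setminus\{0\}$. Since $F$ is equivariant, $\pi_*F^*o\ne0$. Hence $\chi^*o\ne0$, which is $(*)$.

We turn to (2). On $\Gamma$, the maps $\gamma\mapsto\gamma(0)-s\gamma(\frac12)$, $0\le s\le1$, connect $\ev$ to $\chi$. They do not vanish, because $s\gamma(\frac12)$ is an interior point of $K$ for $s<1$. The inclusion $\partial K\subset\R^{2n}\setminus\{0\}$ is a homotopy equivalence, and $\Gamma\to\Sigma$ is an isomorphism in \v Cech cohomology. Thus (2) says that $\chi^*o\ne0$ in $\check H^{2n-1}(\Sigma)$.

If $\chi^*o$ vanishes on $\Sigma$, then by the continuity of \v Cech cohomology it vanishes on an open neighbourhood of $\Sigma$ in $C^0$. By Lemma \ref{approximation_lemma}(a) it vanishes on some $\E_T$ with $T>c$. Conversely, suppose that it vanishes on such an $\E_T$. Take $m$ from Lemma \ref{approximation_lemma}(b) with $2\eta<\min_\Sigma|\chi|$. Then $\chi\circ m$ is homotopic to $\chi$ on $\Sigma$, so $\chi^*o$ vanishes on $\Sigma$. Here we used that singular and \v Cech cohomology agree on the manifold $\E_T$ and on open subsets of $C^0$.
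\end{proof}

It remains to deduce (3) from $(*)$. We first describe the idea. A closed arc of duration less than $c$ can be removed from a loop without increasing the dual action. Glue to a given loop a second loop of duration slightly more than $c$, taken from a family provided by $(*)$. Now remove a window of duration slightly less than $c$, and slide the window from the first loop to the second. In the final position the removal undoes the gluing. In the initial position it shortens the given loop. This relates the topology of $\E_T$ to that of $\E_{T-c}$, with a shift of $2n$ in degree.

Dual loops are glued in a related way in \cite[Section 4]{HK}. The algebraic pattern of the argument comes from the product and coproduct of loops used by Goresky and Hingston \cite{GoH}, and from the estimate of Kislev and Shelukhin for barcodes in terms of the spectral norm \cite{KS}.

For $T>0$ let $V_T$ be the space of $v\in L^2([0,T],\R^{2n})$ with $\int_0^Tv\,dt=0$. We regard $v$ as the velocity of the closed loop $z_v(t)=\int_0^tv$, and define
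\[
\Psi(v)=\frac14\int_0^Th_K^2(-Jv)\,dt-A(z_v),\qquad N_T=\{v\in V_T:\Psi(v)<0\}.
\]
The function $\Psi$ is continuous and positively $2$-homogeneous. It is additive under concatenation, which we denote by $v*w$. Consider the pairs
\[
X_T=(V_T,N_T),\qquad Y=(\R^{2n},\R^{2n}\setminus\{0\}),
\]
and let $[Y]$ generate $H_{2n}(Y)$. As usual, $(B,B')\times(C,C')=(B\times C,\,B'\times C\cup B\times C')$. All our subspaces are open, so the K\"unneth formula applies.

For $z(t)=z_v(Tt)$ one has $\Psi(v)=I_K(z)/T-A(z)$. Hence $N_T$ is homeomorphic to $\E_T\times(0,\infty)$. In particular $N_T$ is empty for $T\le c$, and
\begin{equation}
\label{cone_equation}
H_j(X_T)\cong H_{j-1}(\E_T)\qquad\text{for } j\ge2 .
\end{equation}
For $T'>T$ we obtain a map $\iota:X_T\to X_{T'}$ as follows. Choose a subinterval of $[0,T']$ of length at least $T$, reparametrize $z_v$ affinely by this subinterval, and keep the loop constant outside it. All choices of the subinterval give homotopic maps. Among them are $v\mapsto v*0$, $v\mapsto0*v$, and the map which corresponds to the inclusion $\E_T\subset\E_{T'}$.

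We now define the cutting and the gluing. Fix $0<\varepsilon<c/3$, and put
\[
\sigma=c-\varepsilon,\qquad\tau=c+\varepsilon .
\]
For $T>\sigma$, $s\in[0,T-\sigma]$ and $v\in V_T$, let $\chi_s(v)=\int_s^{s+\sigma}v\,dt$. Let $d_s(v)\in V_{T-\sigma}$ be obtained from $v$ by deleting the interval $[s,s+\sigma]$, closing the gap, and subtracting the mean. Both maps are continuous in $(s,v)$. If $\chi_s(v)=0$, then the deleted arc is a closed loop of duration $\sigma<c$, on which $\Psi\ge0$. Therefore
\begin{equation}
\label{cut_equation}
\chi_s(v)=0\quad\Longrightarrow\quad\Psi(d_sv)\le\Psi(v),
\end{equation}
and $(d_s,\chi_s):X_T\to X_{T-\sigma}\times Y$ is a map of pairs. Since $N_{\tau-\sigma}$ is empty, $\chi_0:X_\tau\to Y$ is a map of pairs as well.

For $\lambda\in[0,1]$ let
\[
R_\lambda v=\big(1-\lambda+\lambda\max\{-\Psi(v),0\}\big)v,\qquad R=R_1 .
\]
This is a homotopy of maps of pairs $X_T\to X_T$ which starts at the identity. The map $R$ sends $V_T\setminus N_T$ to $0$. Hence
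\[
\mu:X_T\times X_\tau\to X_{T+\tau},\qquad\mu(v,w)=Rv*Rw,
\]
is a map of pairs.

\begin{lemma}
\label{slide_lemma}
For $T>\sigma$, the maps of pairs $X_T\times X_\tau\to X_{T+2\varepsilon}\times Y$ given by
\[
(v,w)\mapsto(v*0,\ \chi_0w)\qquad\text{and}\qquad(v,w)\mapsto\big(\mu(d_0v,w),\ \chi_0v\big)
\]
are homotopic.
\end{lemma}

\begin{proof}
We use the following observation twice. Let $(f,\varphi)$ be a map of pairs into $X_{T+2\varepsilon}\times Y$, and let $f'$ be a continuous map into $V_{T+2\varepsilon}$ which agrees with $f$ on $\varphi^{-1}(0)$. Then the linear homotopy from $(f,\varphi)$ to $(f',\varphi)$ consists of maps of pairs.

The maps $\Phi_s=(d_s,\chi_s)\circ\mu$, $0\le s\le T$, form a homotopy. We identify its two ends.

The second component of $\Phi_T$ is $\chi_0Rw$. Where it vanishes we have $Rw\notin N_\tau$, and hence $Rw=0$. At such points the first component is $Rv*0$. Thus $\Phi_T$ is homotopic to $(Rv*0,\chi_0Rw)$. Deforming $R$ to the identity gives the first map of the lemma.

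The second component of $\Phi_0$ is $\chi_0Rv$. Where it vanishes, the first component is $(d_0Rv)*Rw$. Thus $\Phi_0$ is homotopic to the member $\lambda=0$ of the family
\[
(v,w)\mapsto\big((R_\lambda d_0Rv)*Rw,\ \chi_0Rv\big),\qquad0\le\lambda\le1 .
\]
Each member is a map of pairs. Indeed, if $\chi_0Rv=0$, then \eqref{cut_equation} gives $\Psi(R_\lambda d_0Rv)\le0$, with strict inequality when $v\in N_T$. Also $\Psi(Rw)\le0$, with strict inequality when $w\in N_\tau$. The member $\lambda=1$ is the second map of the lemma composed with $R\times\mathrm{id}$, which is homotopic to the identity.
\end{proof}

\begin{proposition}
\label{periodicity_proposition}
Assume $(*)$. Let $k\ge0$ and $kc<T<(k+1)c$. Then $\iota_*:H_j(X_T)\to H_j(X_{T'})$ is zero for every $T'>T$ and every $j\ne2kn$.
\end{proposition}

\begin{proof}
We use induction on $k$. For $k=0$ the set $N_T$ is empty and $V_T$ is contractible, so the claim holds. Let $k\ge1$, and choose $\varepsilon<c/3$ with $T+3\varepsilon<\min\{T',(k+1)c\}$.

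For $\tau/2\le\ell\le\sigma$, the map $w\mapsto\int_0^\ell w\,dt$ does not vanish on $N_\tau$, since both $\ell$ and $\tau-\ell$ are less than $c$. It equals $\chi_0$ for $\ell=\sigma$, and it corresponds to $-\chi$ for $\ell=\tau/2$. By $(*)$ and \eqref{cone_equation}, there is a class $\Theta\in H_{2n}(X_\tau)$ with $(\chi_0)_*\Theta=[Y]$.

Let $\alpha\in H_j(X_T)$, and write $(d_0,\chi_0)_*\alpha=\alpha'\times[Y]$ with $\alpha'\in H_{j-2n}(X_{T-\sigma})$. Apply the two maps of Lemma \ref{slide_lemma} to $\alpha\times\Theta$ and cancel the factor $[Y]$. This gives
\[
\iota_*\alpha=\mu_*(\alpha'\times\Theta)\qquad\text{in }H_j(X_{T+2\varepsilon}).
\]
We have $(k-1)c<T-\sigma<kc$ and $j-2n\ne2(k-1)n$. By induction, $\alpha'$ is killed by the map $v\mapsto0*v$ into $X_{T-\sigma+\varepsilon}$. Since $\mu(0*v,w)=0*\mu(v,w)$, the image of $\alpha$ in $H_j(X_{T+3\varepsilon})$ is zero.
\end{proof}

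\begin{proof}[Proof of Theorem \ref{zoll_theorem}]
Clearly (3) implies (1). By Proposition \ref{degree_proposition}, it remains to show that $(*)$ implies (3).

Fix $k\ge1$. On the interval $(kc,(k+1)c)$ the function $T\mapsto\ind(\E_T)$ is non-decreasing and bounded, and its values are positive integers. It is therefore locally constant outside a finite set. Suppose that it takes the value $m$ at two points $T<T'$ of this interval.

Since $u^m=0$ on $\E_{T'}$, the sequence \eqref{gysin_equation} gives a class $\xi\in H^{2m-1}(\E_{T'})$ with $\pi_*\xi=u^{m-1}$. Since $u^{m-1}\ne0$ on $\E_T$, the restriction of $\xi$ to $\E_T$ is not zero. By \eqref{cone_equation}, the map $\iota_*:H_{2m}(X_T)\to H_{2m}(X_{T'})$ is not zero. Proposition \ref{periodicity_proposition} now forces $m=kn$.

By monotonicity, $\ind(\E_T)=kn$ for all $T\in(kc,(k+1)c)$. This holds for $k=0$ as well, and (3) follows from the definition of the capacities.

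Finally, a map to $\partial K$ which omits a point is null-homotopic. Hence (2) implies that $\ev$ is onto.
\end{proof}

\begin{remark}
\label{coefficients_remark}
With the origin at the centroid, the definition of $c_k$ and the proofs above make sense over any field (on the role of the coefficients see \cite{Deutsch}). Over $\Z/2$ the chord map alone gives $c_{n+1}\ge2c_1$. Indeed, $\chi$ is odd for the shift by half a period, so the $2n$-th power of the degree one generator vanishes in $H^*_{\Z/2}(\E_{2c};\Z/2)$. The restriction from $S^1$ to $\Z/2$ is injective with these coefficients, and it sends $u$ to the square of that generator. This argument has no rational counterpart. The great circles of the unit sphere in $\R^{2n}$ all have $\chi\ne0$, yet they form an $S^1$-space of rational index $2n-1$, since the quotient is a complex quadric of dimension $2n-2$. It is the sign in Lemma \ref{swap_lemma} that rules out such families near the minimum.
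\end{remark}

\end{document}
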